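\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\Hh}{\mathcal H^h}
\newcommand{\Bb}{\overline B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Arm}{Arm}
\DeclareMathOperator{\In}{In}

\begin{document}

\title{Random soups, carpets and exact Hausdorff measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

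\begin{abstract}
Nacu and Werner proved that the carpet of a subcritical, scale-invariant and translation-invariant Poisson soup of planar loops has a deterministic Hausdorff dimension $d$. Under the same assumptions, we prove that its exact Hausdorff gauge is $r^d(\log\log(1/r))^{1-d/2}$. We also construct the Minkowski content of the carpet, show that it is a deterministic multiple of this Hausdorff measure, and determine the order of its upper tail. In particular, for $8/3<\kappa\le4$, the conformally covariant measure on the CLE$_\kappa$ carpet is a Hausdorff measure.
\end{abstract}

\section{Introduction}

This paper is about the precise size of a class of connected random fractals in the plane. The dimension of a set does not say how much mass it carries. For this one looks for an \emph{exact gauge}, that is, a function $h$ such that the Hausdorff measure $\Hh$ of the set is positive and finite. We begin with a model for which the answer is classical.

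\medbreak
{\bf Fractal percolation.}
Divide the unit square into four, keep each piece independently with a fixed probability, and iterate inside the pieces that are kept. When the limit set is not empty, it has a deterministic dimension $d$. Graf, Mauldin and Williams \cite{GMW} showed that its exact gauge is
\begin{equation}\label{gauge}
h(r)=r^d\bigl(\log\log(1/r)\bigr)^{1-d/2}.
\end{equation}
Their analysis rests on the branching structure of the set. This structure is lost if one keeps only the points that are \emph{connected} to the boundary, since connections can go around any given square.

\medbreak
{\bf Soups and their carpets.}
Now remove from a domain $D$ the interiors of a Poisson collection of loops whose law is invariant under translations and dilations. Circles and squares are the simplest choices (see \cite{BC} for the phase transition in such models). The \emph{carpet} $G$ is the closure of the set of points that can still be joined to $\partial D$. Nacu and Werner \cite{NW} proved that, for a subcritical soup, a ring of ratio $t$ is crossed with probability of order $t^{-\alpha}$ for some $\alpha>0$, and that $G$ almost surely has dimension $d=2-\alpha$.

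\medbreak
{\bf The conformally invariant case.}
For the Brownian loop-soup of \cite{LW}, the set $G$ is the carpet of a conformal loop ensemble CLE$_\kappa$ with $8/3<\kappa\le4$ \cite{SW}. Here more is known, and part of it extends to $4<\kappa<8$:
\begin{itemize}
\item The exponent $\alpha$ was computed by Schramm, Sheffield and Wilson \cite{SSW}.
\item Miller and Schoug \cite{MS} constructed a canonical conformally covariant measure on the carpet (see also \cite{CL}).
\item Miller and Yuan \cite{MY} showed that this measure is a multiple of the Minkowski content and has moments of all orders. They also showed that the mass of a small disc of radius $r$ centered on the carpet is $r^{d+o(1)}$.
\end{itemize}
For a single SLE curve, the exact gauge was found recently by OpenAI \cite{OAI}, and it is again of the form (\ref{gauge}). Zhan then identified the Hausdorff measure with the natural length \cite{Z1} and obtained sharp tail bounds for it \cite{Z2}. To our knowledge, no exact gauge was known for the carpet of any soup, CLE included, and the Minkowski content had been constructed only in the conformally invariant case.

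\medbreak
{\bf The results of this paper.}
We treat every soup of simple loops satisfying the subcriticality assumption of \cite{NW}. No rotational or conformal symmetry is required. With $h$ as in (\ref{gauge}), we prove the following.
\begin{itemize}
\item The restriction $m$ of $\Hh$ to $G$ is almost surely nonzero and locally finite in $D$. If $D$ is a disc or a Lipschitz domain, then $0<\Hh(G)<\infty$ almost surely (Theorem \ref{thm:H}).
\item The area measure on the $\eps$-neighborhood of $G$, divided by $\eps^{2-d}$, converges to a deterministic multiple of $m$ (Theorem \ref{thm:M}).
\item The probability that a given disc has mass at least $t$ lies between two bounds of the form $\exp(-\mathrm{const}\cdot t^{2/(2-d)})$ (Theorem \ref{thm:T}).
\end{itemize}
For $8/3<\kappa\le4$, it follows that the Miller--Schoug measure is a multiple of $\Hh$ restricted to the carpet (Corollary \ref{cor:CLE}).

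Several ingredients are borrowed. Obtaining an exact gauge from a tail bound in one direction, and from exceptionally dense scales in the other, is a classical plan \cite{RT,GMW}, also followed in \cite{OAI}. Our multi-point estimate has analogues for critical percolation \cite{Ki} and for SLE \cite{RZ}. Ratio limits for arm events go back to Kesten \cite{Ke}, and their use in an $L^2$ construction of measures follows Garban, Pete and Schramm \cite{GPS}. The difficulty specific to soups is that one loop can affect many scales, with a probability that may decay arbitrarily slowly. We handle it with two contraction inequalities, (\ref{recursion}) and (\ref{contraction}), which come from positive correlations and need no rate of decay.

\medbreak
Section 2 introduces the soups and the paths that we use for gluing. Section 3 determines the exact gauge. Section 4 compares the Hausdorff measure with the Minkowski content, and ends with the case of the Brownian loop-soup.

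\section{Setup}

\subsection{Soups and carpets}

We write $B(x,r)$ and $\Bb(x,r)$ for the open and closed discs, and $A(x;r,R)$ for the ring $\{z:r<|z-x|<R\}$. A path \emph{crosses} this ring if it meets both $\Bb(x,r)$ and $\C\setminus B(x,R)$. Paths are identified with their images. A \emph{loop} $\gamma$ is a Jordan curve, and its \emph{interior} $O(\gamma)$ is the bounded component of its complement.

Let $\mu$ be a nonzero measure on loops that is invariant under translations and dilations. We assume that it is {\bf thin}, meaning that
$$\tau(L):=\mu(\{\gamma:\gamma\hbox{ crosses }A(0;1,L)\})<\infty\quad\hbox{for all }L>1.$$
Then $\tau(L)\to0$ as $L\to\infty$, and the loops that meet a given bounded set and have diameter bounded below have finite mass. The {\bf soup} $\Gamma$ is a Poisson process with intensity $\mu$, and $\Gamma_U$ is the set of its loops that are contained in $U$. The letters $c$ and $C$ denote positive constants that depend only on $\mu$ and may change from line to line.

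Throughout, $D$ is a bounded simply connected domain, so that $\C\setminus D$ is connected and unbounded. Given a countable family $\omega$ of loops, a path is {\bf vacant} for $\omega$ if it avoids $O(\gamma)$ for all $\gamma\in\omega$. When the loops of $\omega$ lie in $D$, let $G^\circ(D,\omega)$ be the set of points of $D$ that are joined to $\partial D$ by such a path, and let $G(D,\omega)$ be its closure in $D$. The {\bf carpet}, as defined in \cite{NW}, is
$$G=G_D=G(D,\Gamma_D).$$
We write $G^\circ$ for $G^\circ(D,\Gamma_D)$.

Events asserting the existence of paths are analytic sets, so we work with the completed probability space. A function of the soup is \emph{decreasing} if adding loops cannot increase it. We will often use the Harris--FKG inequality \cite[Theorem 20.4]{LP}: two square-integrable decreasing functions of a Poisson process are positively correlated. Consequently, a decreasing and an increasing function are negatively correlated. We also need the following form of ergodicity.

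\begin{lemma}\label{lem:mix}
Let $W$ be an event, and let $W_j$ be the event that $(\Gamma-x_j)/u_j$ satisfies $W$, where $x_j\in\C$ and $0<u_{j+1}\le u_j/2$. Then $n^{-1}\sum_{j\le n}1_{W_j}\to P(W)$ in $L^2$, uniformly in the choice of $(x_j,u_j)$. If $P(W)>0$, then almost surely infinitely many $W_j$ occur.
\end{lemma}

\begin{proof}
We can approximate $1_W$ in $L^2$ by the indicator of an event that depends only on the loops with diameter in $[1/N,N]$. The $i$-th and $j$-th copies of that event are independent when $2^{|i-j|}>N^2$. This gives the first claim, and the second follows by taking an almost surely convergent subsequence.
\end{proof}

\subsection{Free paths and nets}

Every point of the plane is surrounded by loops of $\Gamma$, so no path is vacant for the whole soup. We use a weaker notion. A path is {\bf free} for $\omega$ if, for each $\gamma\in\omega$, it is either disjoint from $O(\gamma)$ or contained in $O(\gamma)$. When no family is mentioned, we mean free for $\Gamma$. The following facts are immediate.
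\begin{itemize}
\item[(F1)] A subpath of a free path is free, and so is the union of two intersecting free paths. Freeness is preserved when loops are removed, and it is not affected by loops that do not meet the path.
\item[(F2)] A path that is free for $\omega$ and has one point outside $\bigcup_{\gamma\in\omega}O(\gamma)$ is vacant for $\omega$. In particular, if a free path starts at $y\in D$ and meets $G^\circ$ or $\C\setminus D$, then $y\in G^\circ$.
\end{itemize}
A {\bf barrier} in $A(x;r,R)$ is a path $\sigma$ contained in this ring that meets every path crossing the ring. Let $\In(\sigma)$ be the component of $\C\setminus\sigma$ containing $\Bb(x,r)$.
\begin{itemize}
\item[(F3)] We have $\In(\sigma)\subset B(x,R)$, and a connected set that avoids $\sigma$ and meets $\In(\sigma)$ is contained in $\In(\sigma)$. In particular, if $\Bb(x,r)$ meets $\C\setminus D$, then so does $\sigma$.
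\end{itemize}
For the rest of the paper, we make the following hypothesis.

\medbreak\noindent
{\bf Subcriticality assumption.}
{\sl With positive probability, there is a free Jordan curve that surrounds the origin.}
\medbreak

Nacu and Werner assume that, with positive probability, there is a loop $\ell$ around the origin such that no $\gamma\in\Gamma$ satisfies both $\ell\cap O(\gamma)\ne\emptyset$ and $\gamma\cap O(\ell)\neq\emptyset$. They note that this implies thinness. It also implies our assumption. Indeed, choose $r<R$ so that such an $\ell$ exists in $A(0;r,R)$ with positive probability. It can fail to be free only because of a loop $\gamma$ that touches $\ell$ and satisfies $O(\ell)\subset O(\gamma)$. Such a loop meets $B(0,R)$ and has diameter at least $2r$. The loops with these two properties have finite mass, so by FKG they are all absent with positive conditional probability.

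\begin{lemma}\label{lem:net}
There are $M\ge2$, $q>0$ and a class $\cJ$ of Jordan curves with the following properties.
\begin{itemize}
\item Each curve of $\cJ$ lies in $B(0,M)$ and surrounds $\Bb(0,1)$.
\item If $v,v'$ are neighbors in $\Z^2$, then every curve of $v+\cJ$ meets every curve of $v'+\cJ$.
\item With probability $q$, some curve of $\cJ$ is free.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling, there is an $M$ such that a free curve with the first property exists with positive probability. Sort these curves into finitely many classes, by recording the minima and maxima of both coordinates up to an error $1/2$. Let $\cJ$ be a class that contains a free curve with positive probability. If $\sigma\in\cJ$ and $\sigma'\in1+\cJ$, their interiors overlap. They are not nested, because $\sigma$ extends further to the left and $\sigma'$ further to the right. Hence the two curves meet. Vertical neighbors are treated in the same way.
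\end{proof}

Let $\cN(v,\delta)$ be the decreasing event that some curve of $v+\delta\cJ$ is free. Such a curve is a barrier in $A(v;\delta,M\delta)$. Let $V$ be a finite connected subset of a translate of $\delta\Z^2$. By FKG, all the events $\cN(v,\delta)$, $v\in V$, hold with probability at least $q^{\#V}$. The corresponding curves then form a single free path, which we call a {\bf net} on $V$.

Our main example is
$$V_N=\{v\in N^{-1}\Z^2:\ 5/4\le|v|\le7/4\}.$$
For $N$ larger than some constant $N_0$, this set is connected and has of order $N^2$ points, the discs $\Bb(v,M/N)$ lie in $A(0;1,2)$, and the discs $B(v,1/N)$ cover the circle of radius $3/2$. A net on $V_N$ is then a barrier in $A(0;1,2)$. Together with Lemma \ref{lem:mix}, this gives
\begin{equation}\label{barrier}
\begin{aligned}
&P(\hbox{there is a free barrier in }A(x;r,2r))=:q_1>0,\\
&P(\hbox{there is a free barrier in }A(x;r,R))\to1\quad\hbox{as }R/r\to\infty.
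\end{aligned}
\end{equation}
Nets along a line show that every ring has a free crossing with positive probability.

\subsection{Crossing probabilities}

Let $\Arm(x;r,R)$ be the event that $A(x;r,R)$ is crossed by a path that is vacant for $\Gamma_{A(x;r,R)}$. It implies the same event for every concentric sub-ring, and these events are independent for disjoint rings. By (F2), a free crossing implies $\Arm(x;r,R)$. For $t>1$, put
$$a(t)=P(\Arm(0;1,t)),\qquad f(t)=P(A(0;1,t)\hbox{ has a free crossing}).$$
The next lemma is essentially Corollary 8 of \cite{NW}. We recall the argument because we also need it for $f$.

\begin{lemma}\label{lem:arm}
There is $\alpha\in(0,1]$ such that $ct^{-\alpha}\le f(t)\le a(t)\le Ct^{-\alpha}$ for all $t>1$.
\end{lemma}

\begin{proof}
Independence gives $a(st)\le a(s)a(t)$. The loops that meet $\{1\le|z|\le t\}$ without being contained in $A(0;1/2,2t)$ have mass at most $2\tau(2)$. If they are absent and $\Arm(0;1/2,2t)$ holds, then $A(0;1,t)$ has a free crossing. Hence $f(t)\ge ca(4t)$.

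Gluing two free crossings with a barrier in $A(0;s,2s)$ gives $f(st)\ge q_1f(2s)f(t)$ for $t\ge2$. Therefore $a(64st)\ge c\,a(64s)a(64t)$. So $a$ is submultiplicative, while $t\mapsto c\,a(64t)$ is positive and supermultiplicative. Fekete's lemma yields $t^{-\alpha}\le a(t)\le Ct^{-\alpha}$ for some finite $\alpha\ge0$.

By translation invariance, the loops surrounding the origin have positive mass. Hence $a(t)<1$ for some $t$, and $\alpha>0$. On $\cN(0,1)$, the event $\Arm(x;\eps,1)$ holds for every $x$ within distance $\eps$ of the free curve. These points form a subset of $B(0,M+1)$ of area at least $c\eps$. Taking expectations gives $c\eps\le C\eps^\alpha$ for small $\eps$, so $\alpha\le1$.
\end{proof}

Suppose that $r<R$ and $B(x,R)\subset D$. Then $G_D\cap B(x,r)$ is contained in $G_{B(x,r)}$. It is empty unless $\Arm(x;r,R)$ holds, and this event is independent of $\Gamma_{B(x,r)}$. Thus, for any nonnegative increasing set function $\Theta$ with $\Theta(\emptyset)=0$,
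\begin{equation}\label{local}
E\,\Theta(G_D\cap B(x,r))\le C(r/R)^\alpha\,E\,\Theta(G_{B(x,r)}).
\end{equation}

\section{Hausdorff measure}

\subsection{Preliminaries}

From now on $d=2-\alpha$, so that
$$h(r)=r^d(\log\log(1/r))^{\alpha/2}.$$
We use $h$ only on an interval $(0,r_0]$ on which it is positive and increasing. Since $h(ur)/h(r)\to u^d$ as $r\to0$, we have the exact scaling rule $\Hh(x+uS)=u^d\,\Hh(S)$. We define two measures on $D$:
$$m(S)=\Hh(G\cap S),\qquad m_\eps(S)=\eps^{-\alpha}\area\{x\in S:\dist(x,G)<\eps\}.$$
If $\dist(x,G)<\eps<\dist(x,\partial D)$, then $\Arm(x;\eps,\dist(x,\partial D))$ holds. Hence, for all $\eps>0$,
\begin{equation}\label{first}
E\,m_\eps(S)\le C\int_S\dist(x,\partial D)^{-\alpha}\,d^2x.
\end{equation}

Here is the reason for the form of $h$. A net of mesh $r/N$ in a disc of radius $r$ has probability about $e^{-CN^2}$, and it produces a mass of order $N^2(r/N)^d=N^\alpha r^d$. Among $\log(1/r)$ scales, one can expect to find such a net with $N^2$ of order $\log\log(1/r)$. The moment estimates below show that no other mechanism is more efficient.

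\subsection{Higher moment estimates}

\begin{lemma}\label{lem:kpoint}
Let $0<\eps<\rho$ and let $x_1,\dots,x_k$ be distinct points. Put $\ell_1=\rho$ and $\ell_i=\min(\rho,\min_{j<i}|x_i-x_j|)$ for $i\ge2$. Then
$$P\Bigl(\bigcap_{i\le k}\Arm(x_i;\eps,\rho)\Bigr)\le C^k\prod_{i\le k}(\eps/\ell_i)^\alpha.$$
\end{lemma}

\begin{proof}
A \emph{shell} around $x_i$ is a ring $A(x_i;2^n\eps,2^{n+1}\eps)$ with $n\ge0$. We build a family of disjoint shells in $k$ steps. At step $i$, we delete the shells of the current family that meet $B(x_i,\ell_i/2)$, and then add all the shells around $x_i$ that are contained in this disc. The number $n_i$ of added shells satisfies $2^{-n_i}\le4\eps/\ell_i$.

Consider a shell around $x_j$ that is deleted at step $i$. It contains a point $z\in B(x_i,\ell_i/2)$, and $|z-x_j|>\ell_i/2$. Its width therefore exceeds $\ell_i/4$, so it contains a disc of radius $\ell_i/8$ whose closure contains $z$. These discs are disjoint and lie in $B(x_i,3\ell_i/4)$. Comparing areas, at most $36$ shells are deleted at each step.

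In the final family, merge each maximal run of consecutive shells around the same point into one ring. This gives at most $37k$ disjoint rings, made of at least $\sum_in_i-36k$ shells in total. The event in the lemma implies the arm event in each of these rings. By independence and Lemma \ref{lem:arm}, its probability is at most $C^{37k}2^{-\alpha(\sum_in_i-36k)}$.
\end{proof}

\begin{corollary}\label{cor:mom}
For $\eps<\rho$, $r\le\rho$, $z\in\C$ and all integers $k\ge1$,
$$E\Bigl[\bigl(\eps^{-\alpha}\area\{x\in B(z,r):\Arm(x;\eps,\rho)\hbox{ holds}\}\bigr)^k\Bigr]\le C^k(k!)^{\alpha/2}\,r^{dk}\,(r/\rho)^\alpha.$$
\end{corollary}

\begin{proof}
We integrate the bound of Lemma \ref{lem:kpoint} over $x_k,x_{k-1},\dots,x_1$, in this order. The points of $B(z,r)$ within distance $t$ of $\{x_1,\dots,x_{i-1}\}$ have area at most $\pi\min(r^2,it^2)$. So for $i\ge2$,
$$\int_{B(z,r)}\ell_i^{-\alpha}\,d^2x_i\le\pi r^2\rho^{-\alpha}+\int_0^\infty\alpha t^{-\alpha-1}\pi\min(r^2,it^2)\,dt\le Ci^{\alpha/2}r^d.$$
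The last integral, over $x_1$, equals $\pi r^d(r/\rho)^\alpha$.
\end{proof}

\subsection{The mass attached to one curve of a net}

Let $Z(v,\delta)$ be the closure of the set of points of $B(v,\delta)$ that are joined to $\partial B(v,M\delta)$ by a free path. This set decreases when loops are added, and it depends only on the loops that meet $\Bb(v,M\delta)$. The paths in its definition meet the curve given by $\cN(v,\delta)$, when that event holds. So (F1) and (F2) give the following.
\begin{itemize}
\item[(F4)] Suppose that $B(v,\delta)\subset D$, and that a curve of $v+\delta\cJ$ is part of a free path that meets $G^\circ$ or $\C\setminus D$. Then $Z(v,\delta)\cap D\subset G$.
\end{itemize}
Let $\nu_\eps^{v,\delta}$ be $\eps^{-\alpha}$ times the area measure on $\{y\in B(v,\delta/2):\dist(y,Z(v,\delta))<\eps\}$, and let $\|\nu_\eps^{v,\delta}\|$ be its total mass.

\begin{lemma}\label{lem:cell}
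There are constants $c_1,c_2>0$ such that, for all $v$ and $\delta$:
\begin{itemize}
\item[(i)] $P(\|\nu_\eps^{v,\delta}\|\ge c_1\delta^d)\ge c_1$ whenever $\eps\le\delta/2$;
\item[(ii)] $P\bigl(\Hh(Z(v,\delta)\cap\Bb(v,\delta/2))\ge c_2\delta^d\bigr)\ge c_2$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we can take $v=0$ and $\delta=1$, and we drop them from the notation. For $y\in B(0,1/2)$, the event $\dist(y,Z)<\eps$ implies $\Arm(y;\eps,1)$, and it is implied by a free crossing of $A(y;\eps/2,2M)$. Hence $E\|\nu_\eps\|\ge c$ by Lemma \ref{lem:arm}, and $E\|\nu_\eps\|^2\le C$ by Corollary \ref{cor:mom}. The Paley--Zygmund inequality gives (i).

For (ii), let $t$ be a large constant. Call a dyadic square $Q$ of side $2^{-n}$, $n\ge3$, \emph{heavy} if $\nu_\eps(Q)>t\,2^{-nd}(\log n)^{\alpha/2}$. Take $k=\lceil\log n\rceil$, so that $(k+1)!\le(4\log n)^k$. By Corollary \ref{cor:mom},
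$$E[\nu_\eps(Q)1_{Q\text{ heavy}}]\le\frac{E[\nu_\eps(Q)^{k+1}]}{(t\,2^{-nd}(\log n)^{\alpha/2})^k}\le C4^{-n}(C/t)^k\le C4^{-n}n^{-2},$$
provided that $t$ is large enough. Let $\nu'_\eps$ be obtained from $\nu_\eps$ by removing all heavy squares with $n\ge n_0$. The expected mass removed is at most $C/n_0$, and we choose $n_0$ so that this is at most $c_1^2/4$. Then $P(\|\nu_\eps'\|\ge c_1/2)\ge c_1/2$. Moreover, by construction, $\nu'_\eps(Q)\le Ch(2^{-n})$ for every dyadic square of side $2^{-n}$ with $n\ge n_0$.

With probability at least $c_1/2$, we thus have $\|\nu'_\eps\|\ge c_1/2$ for infinitely many $\eps$ of the form $2^{-j}$. On this event, take a weak limit $\nu'$ along a subsequence of these values. It is carried by $Z\cap\Bb(0,1/2)$, has mass at least $c_1/2$, and satisfies $\nu'(U)\le Ch(\diam U)$ for all sufficiently small Borel sets $U$. The mass distribution principle gives (ii).
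\end{proof}

\subsection{Covering the carpet of a disc}

We first show that a typical point sees a dense net at some scale. Let $\rho$ be small, let $b>0$ be a small constant, and set
$$\eps=\rho^2,\qquad N=\lfloor b\,(\log\log(1/\rho))^{1/2}\rfloor,\qquad J=\{8^{-j}:j\in\Z\}\cap[\rho^{3/2},\rho/4].$$
For $r\in J$, put $\delta=r/N$. When $\rho$ is small enough, $N>N_0$ and $\eps\le\delta/2$. Let $W(x,r)$ be the decreasing event that, for every $v\in x+rV_N$, the event $\cN(v,\delta)$ holds and $\|\nu_\eps^{v,\delta}\|\ge c_1\delta^d$. By FKG and Lemma \ref{lem:cell}(i), we can fix $b$ so that
$$P(W(x,r))\ge(qc_1)^{\#V_N}\ge e^{-CN^2}\ge(\log(1/\rho))^{-1/2}.$$
Say that $x$ is \emph{good} if $W(x,r)$ holds for some $r\in J$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:bad}
The probability $p(\rho)$ that $x$ is bad tends to $0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
The rings $A_r=A(x;r/2,4r)$, $r\in J$, are disjoint. Let $W'(r)$ be the event that $W(x,r)$ holds for the smaller soup $\Gamma_{A_r}$, so that $P(W'(r))\ge P(W(x,r))$. Let $T(r)$ be the event that every loop of $\Gamma$ that meets the closure of $A(x;r,2r)$ is contained in $A_r$. Its probability is a positive constant, by thinness. All paths involved in $W(x,r)$ can be taken in $A(x;r,2r)$, so (F1) gives $W'(r)\cap T(r)\subset W(x,r)$.

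The events $T(r)$ depend only on loops that are contained in none of the rings $A_{r'}$, $r'\in J$. So the events $W'(r)$ are independent of each other and of the family $(T(r))_{r\in J}$. By Lemma \ref{lem:mix}, with probability tending to $1$, at least $c\log(1/\rho)$ of the events $T(r)$ occur. Hence
$$p(\rho)\le o(1)+\bigl(1-(\log(1/\rho))^{-1/2}\bigr)^{c\log(1/\rho)}\longrightarrow0.\qedhere$$
\end{proof}

This convergence may be too slow for us to cover the neighborhoods of bad points by single discs. We will instead restart the whole procedure in each of them, with the large loops removed. Let $\Psi(S)$ be the infimum of $\sum_ih(\diam U_i)$ over all countable covers of $S$ by sets of diameter at most $r_0$. Define
$$\psi(\rho)=\rho^{-d}\,E\,\Psi\bigl(G_{B(0,2\rho)}\cap\Bb(0,\rho)\bigr).$$

\begin{proposition}\label{prop:psi}
We have $\psi(\rho)\le C$ for all sufficiently small $\rho$.
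\end{proposition}

\begin{proof}
Take $D=B(0,2\rho)$. Cover $\Bb(0,\rho)$ by at most $C(\rho/\eps)^2$ discs $\Bb(x,\eps)$ with deterministic centers $x\in\Bb(0,\rho)$.

Suppose that $x$ is good and that $\Bb(x,\eps)$ meets $G$. Choose $r=r_x\in J$ such that $W(x,r)$ holds. A path that is vacant for $\Gamma_D$ joins $B(x,2\eps)$ to $\partial D$. It crosses $A(x;r,2r)$, so it meets the net on $x+rV_N$. By (F4), all the sets $Z(v,\delta)$, $v\in x+rV_N$, are contained in $G$. The discs $B(v,\delta/2)$ are disjoint, so
$$m_\eps(B(x,2r))\ge cN^2\delta^d=cN^\alpha r^d\ge c\,h(12r).$$
The last step uses $\log\log(1/r)\le2\log\log(1/\rho)$. By Vitali's lemma, we can select disjoint discs among these $B(x,2r_x)$ so that the corresponding discs $B(x,6r_x)$ cover all of them. The part of $G$ lying in discs $\Bb(x,\eps)$ with good centers therefore has content $\Psi$ at most $Cm_\eps(B(0,3\rho/2))$. By (\ref{first}), the expectation of this quantity is at most $C\rho^d$.

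Next, $\Psi(G\cap\Bb(x,\eps))$ is a decreasing function of the soup, while the event that $x$ is bad is increasing. By FKG, and by (\ref{local}) with radii $2\eps$ and $\rho$,
$$E\bigl[\Psi(G\cap\Bb(x,\eps))1_{x\text{ bad}}\bigr]\le p(\rho)\,E\,\Psi(G\cap\Bb(x,\eps))\le Cp(\rho)(\eps/\rho)^\alpha\eps^d\psi(\eps).$$
We sum over $x$ and use $(\rho/\eps)^2(\eps/\rho)^\alpha\eps^d=\rho^d$. This gives $\psi(\rho)\le C+Cp(\rho)\psi(\rho^2)$. By Lemma \ref{lem:bad}, for all small $\rho$,
\begin{equation}\label{recursion}
\psi(\rho)\le C+\tfrac12\psi(\rho^2).
\end{equation}
Covering by a single disc shows that $\psi(\rho)\le\rho^{-d}h(2\rho)\le C(\log\log(1/\rho))^{\alpha/2}$. Iterating (\ref{recursion}) $n$ times, we get
$$\psi(\rho)\le2C+2^{-n}C\bigl(n+\log\log(1/\rho)\bigr)^{\alpha/2}.$$
It remains to let $n\to\infty$.
\end{proof}

\subsection{General domains}

We can now determine the exact gauge of the carpet.

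\begin{theorem}\label{thm:H}
Let $\mu$ be thin and subcritical, and let $D$ be a bounded simply connected domain. For every Borel set $S\subset D$,
\begin{equation}\label{mean}
E\,\Hh(G\cap S)\le C\int_S\dist(x,\partial D)^{-\alpha}\,d^2x.
\end{equation}
Almost surely, $\Hh(G\cap U)>0$ for every open set $U$ that meets $\partial D$. Furthermore $\alpha<1$, so that $0<\Hh(G)<\infty$ almost surely when $D$ is a Lipschitz domain.
\end{theorem}

\begin{proof}
Let $z\in D$, $R=\dist(z,\partial D)$ and $s\le R/4$. For small $\rho$, cover $\Bb(z,s)$ by at most $C(s/\rho)^2$ discs $\Bb(x,\rho)$ centered in $\Bb(z,s)$. By (\ref{local}) and Proposition \ref{prop:psi},
$$E\sum_x\Psi(G\cap\Bb(x,\rho))\le C(s/\rho)^2(\rho/R)^\alpha\rho^d=Cs^2R^{-\alpha}.$$
The covers defining $\Psi(G\cap\Bb(x,\rho))$ can be taken inside $\Bb(x,\rho)$. So Fatou's lemma, as $\rho\to0$, gives $E\,m(\Bb(z,s))\le Cs^2R^{-\alpha}$. Decomposing open sets into small dyadic squares, we get (\ref{mean}) for open sets, and then for Borel sets by outer regularity.

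Now fix $z\in\partial D$. Choose $x_j\in D$ tending to $z$, such that the distances $u_j=\dist(x_j,\partial D)$ satisfy $u_{j+1}\le u_j/2$. Let $W_j$ be the event that $\cN(x_j,u_j)$ holds and that $\Hh(Z(x_j,u_j)\cap\Bb(x_j,u_j/2))>0$. These are rescaled copies of one event, which has positive probability by FKG and Lemma \ref{lem:cell}(ii). By Lemma \ref{lem:mix}, almost surely infinitely many of them occur. On $W_j$, the free curve around $\Bb(x_j,u_j)$ meets $\C\setminus D$ by (F3), so $m(\Bb(x_j,u_j/2))>0$ by (F4). We apply this to a countable dense set of points $z\in\partial D$.

Finally, $G$ is almost surely nonempty, so it contains a nonconstant path in $D$. If $\alpha$ were equal to $1$, then $h(r)/r$ would tend to infinity, and this path would have infinite $\Hh$-measure. This contradicts (\ref{mean}). Hence $\alpha<1$, and the integral in (\ref{mean}) is finite for $S=D$ when $D$ is Lipschitz.
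\end{proof}

In particular, we recover the result $\dim G=2-\alpha$ of \cite{NW}. We also see that the measure of $G$ in the gauge $r^d(\log\log(1/r))^\beta$ is zero for $\beta<\alpha/2$ and infinite for $\beta>\alpha/2$. The usual $d$-dimensional Hausdorff measure of $G$ therefore vanishes.

\section{Approximating the Hausdorff measure}

\subsection{Forgetting the environment}

We now compare the mass that the carpet puts in a small disc with the probability that it visits this disc. The aim is to show that the ratio of the two hardly depends on what happens far away. Fix $K\ge1$, and define two increasing set functions
$$X(S)=\min\bigl(K,\Hh(S\cap B(0,1))\bigr),\qquad Y(S)=1_{S\cap B(0,1)\ne\emptyset}.$$
Note that $0\le X\le KY$.

For $r\ge1$, let $\cL_r$ be the set of loops that meet $B(0,r)$. An {\bf environment at scale $r$} is a pair $(D,\omega)$, where $D\supset B(0,r)$ is a bounded simply connected domain and $\omega$ is a countable family of loops in $D$ that do not belong to $\cL_r$. Its carpet is the random set
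$$\widetilde G=G\bigl(D,\omega\cup(\Gamma_D\cap\cL_r)\bigr).$$
Let $\lambda^-_r$ and $\lambda^+_r$ be the infimum and supremum of $EX(\widetilde G)/EY(\widetilde G)$, over all environments at scale $r$ for which the denominator is positive. Both lie in $[0,K]$, and every environment at scale $r$ satisfies
\begin{equation}\label{env}
\lambda_r^-\,EY(\widetilde G)\le EX(\widetilde G)\le\lambda^+_r\,EY(\widetilde G).
\end{equation}
For $R>r$, conditioning on $\Gamma\setminus\cL_r$ turns an environment at scale $R$ into a random environment at scale $r$. Hence the intervals $[\lambda_r^-,\lambda_r^+]$ decrease as $r$ increases.

\begin{proposition}\label{prop:ratio}
As $r\to\infty$, the intervals $[\lambda^-_r,\lambda^+_r]$ shrink to a single point $\lambda(K)$.
\end{proposition}

\begin{proof}
Fix $r\ge1$ and $L>1$, and put $s=Lr$ and $R=8s$. Let $(D,\omega)$ be an environment at scale $R$ whose carpet satisfies $EY(\widetilde G)>0$. We compare $\widetilde G$ with the carpet $G_*=G_{D_*}$ of the disc $D_*=B(0,2s)$, which does not depend on the environment. Put
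$$\Gamma'=\Gamma\setminus\cL_r,\qquad\omega'=\omega\cup(\Gamma_D\cap\Gamma'\cap\cL_R).$$
Given $\Gamma'$, the sets $\widetilde G$ and $G_*$ are the carpets of the environments $(D,\omega')$ and $(D_*,\Gamma_{D_*}\cap\Gamma')$ at scale $r$. Consider the following events.
\begin{itemize}
\item $\cA$: some path that is vacant for $\omega'$ joins $\Bb(0,2s)$ to $\partial D$. This is a decreasing function of $\Gamma'$. It is independent of $\Gamma_{D_*}$, because the path can be taken outside $D_*$.
\item $\cB$: there are a barrier $\sigma$ in $A(0;s,2s)$, a barrier in $A(0;2s,4s)$ and a crossing of $A(0;s,4s)$, all free for $\Gamma'$. This is a decreasing function of $\Gamma'$ that does not depend on the environment. By FKG, $P(\cB)\ge q_2:=q_1^2f(4)>0$.
\item $\cE$: some loop of $\Gamma\cap\cL_r$ is not contained in $B(0,s)$. This event is increasing, and $P(\cE)\le\tau(L)$.
\end{itemize}
The family $\omega''=\omega'\cup(\Gamma_D\cap\cL_r)$ that defines $\widetilde G$ contains $\Gamma_{D_*}$. Hence $\widetilde G\cap D_*\subset G_*$ and $Y(\widetilde G)\le1_\cA Y(G_*)$, so that
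\begin{equation}\label{Yup}
EY(\widetilde G)\le P(\cA)\,EY(G_*).
\end{equation}

We claim that
\begin{equation}\label{same}
\widetilde G\cap B(0,s)=G_*\cap B(0,s)\quad\hbox{on }\cA\cap\cB\cap\cE^c.
\end{equation}
The three paths in $\cB$ can be taken in $\Bb(0,4s)$. They are then free for $\omega'$, since the loops of $\omega$ avoid $B(0,8s)$. Their union is a path that meets the path given by $\cA$. By (F2), $\sigma$ is vacant for $\omega'$ and is joined to $\partial D$ by a path that is vacant for $\omega'$. Run this path from $\partial D$ until it first meets $\sigma$; it then avoids $\Bb(0,s)$. On $\cE^c$, both this path and $\sigma$ are therefore vacant for $\omega''$.

Now take a path from $y\in B(0,s)$ to $\partial D_*$ that is vacant for $\Gamma_{D_*}$, and stop it when it first meets $\sigma$. Suppose that it meets $O(\gamma)$ for some $\gamma\in\omega''$. By (F3) we have $O(\gamma)\subset\In(\sigma)$, so $\gamma\subset\In(\sigma)\cup\sigma\subset D_*$. Thus $\gamma\in\Gamma_{D_*}$, which is a contradiction. Hence $y\in G^\circ(D,\omega'')$, and (\ref{same}) follows by taking closures.

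Let $F$ be either of the two set functions
$$F^-=X-\lambda_r^-Y,\qquad F^+=\lambda_r^+Y-X.$$
Then $|F|\le KY$. By (\ref{env}), the conditional expectations $E[F(\widetilde G)\mid\Gamma']$ and $u=E[F(G_*)\mid\Gamma']$ are nonnegative. The event $\cA\cap\cB$ is determined by $\Gamma'$, so (\ref{same}) gives
$$EF(\widetilde G)\ge E[F(\widetilde G)1_{\cA\cap\cB}]\ge E[u1_{\cA\cap\cB}]-2K\,E[Y(G_*)1_\cA1_\cE].$$
By FKG and independence, the last expectation is at most $\tau(L)P(\cA)EY(G_*)$. The variable $u$ is a function of $\Gamma_{D_*}$. Applying FKG to the remaining loops gives $P(\cA\cap\cB\mid\Gamma_{D_*})\ge P(\cA)P(\cB\mid\Gamma_{D_*})$. Since $u\ge0$, we get
$$E[u1_{\cA\cap\cB}]\ge P(\cA)E[u1_\cB]=P(\cA)E[F(G_*)1_\cB].$$
Using (\ref{Yup}) and the fact that $EF(\widetilde G)\ge0$, we conclude that
$$\frac{EF^\pm(\widetilde G)}{EY(\widetilde G)}\ge w^\pm-2K\tau(L),\qquad\hbox{where }w^\pm=\frac{E[F^\pm(G_*)1_\cB]}{EY(G_*)}.$$
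The numbers $w^\pm$ do not depend on the environment. Taking the infimum over environments gives
$$\lambda_R^--\lambda_r^-\ge w^--2K\tau(L),\qquad\lambda_r^+-\lambda_R^+\ge w^+-2K\tau(L).$$
Since $F^-+F^+=(\lambda_r^+-\lambda_r^-)Y$, one more application of FKG shows that $w^-+w^+\ge q_2(\lambda_r^+-\lambda_r^-)$. Therefore
\begin{equation}\label{contraction}
\lambda^+_{8Lr}-\lambda^-_{8Lr}\le(1-q_2)(\lambda_r^+-\lambda_r^-)+4K\tau(L).
\end{equation}
Letting $r\to\infty$ shows that the limiting length of the intervals is at most $4K\tau(L)/q_2$. We then let $L\to\infty$.
\end{proof}

\subsection{The Minkowski content}

For $x\in D$ and small $\eps$, define
$$X_x=\min\bigl(K,\eps^{-d}m(B(x,\eps))\bigr),\qquad Y_x=1_{\dist(x,G)<\eps},\qquad\Delta_x=X_x-\lambda(K)Y_x.$$
The first two variables are the values of $X$ and $Y$ at $(G-x)/\eps$, and $|\Delta_x|\le KY_x$.

\begin{lemma}\label{lem:L2}
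For every continuous $\varphi$ with compact support in $D$, the integral $\eps^{-\alpha}\int\varphi(x)\Delta_x\,d^2x$ tends to $0$ in $L^2$ as $\eps\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:kpoint}, for $x,y$ in the support of $\varphi$, the quantity $\eps^{-2\alpha}E|\Delta_x\Delta_y|$ is bounded by a multiple of $|x-y|^{-\alpha}$, uniformly in small $\eps$. By dominated convergence, it is enough to show that $\eps^{-2\alpha}E[\Delta_x\Delta_y]\to0$ for fixed $x\ne y$.

Choose $\rho$ so that $B(x,\rho)$ and $B(y,\rho)$ are disjoint subsets of $D$. Fix $r\ge1$ and let $\eps<\rho/r$. Let $\omega'$ be the set of loops of $\Gamma_D$ that do not meet $B(x,r\eps)$. Define $Y'_y$ and $\Delta'_y$ like $Y_y$ and $\Delta_y$, with $G(D,\omega')$ in place of $G$. Then $Y_y\le Y_y'$. If $Y_xY'_y=1$, both $\Arm(x;\eps,\rho)$ and $\Arm(y;\eps,\rho)$ hold, so
$$E[Y_xY'_y]\le C(\eps/\rho)^{2\alpha}.$$
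Given $\omega'$, the set $(G-x)/\eps$ is the carpet of an environment at scale $r$, and $\Delta'_y$ is known. By (\ref{env}),
$$|E[\Delta_x\Delta'_y]|\le K(\lambda_r^+-\lambda_r^-)\,E[Y_xY'_y].$$

Let $\cS$ be the event that there is a free barrier $\sigma$ in $A(x;r\eps,\rho)$. Suppose that $\cS$ holds and that $Y_x=1$. Then $\sigma\subset G^\circ$ by (F2). By (F3), the loops of $\Gamma_D\setminus\omega'$ have their interiors in $\In(\sigma)$. So a path from $B(y,\eps)$ to $\partial D$ that is vacant for $\omega'$ is also vacant for $\Gamma_D$ until it first meets $\sigma$ or $\partial D$. Its starting point therefore belongs to $G^\circ$. It follows that $\Delta_y=\Delta'_y$ on this event. As $Y_xY'_y$ is decreasing and $\cS^c$ is increasing, FKG gives
$$|E[\Delta_x(\Delta_y-\Delta'_y)]|\le2K^2E[Y_xY'_y1_{\cS^c}]\le2K^2P(\cS^c)\,E[Y_xY'_y].$$
By (\ref{barrier}), $P(\cS^c)\to0$ as $\eps\to0$. Thus
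$$\limsup_{\eps\to0}\eps^{-2\alpha}|E[\Delta_x\Delta_y]|\le CK\rho^{-2\alpha}(\lambda_r^+-\lambda_r^-).$$
We let $r\to\infty$ and apply Proposition \ref{prop:ratio}.
\end{proof}

\begin{theorem}\label{thm:M}
There is a constant $\theta\in(0,\infty)$, depending only on $\mu$, such that for every bounded simply connected $D$, every continuous $\varphi$ with compact support in $D$ and every $p\in[1,\infty)$,
$$\eps^{d-2}\int_D\varphi(x)1_{\dist(x,G)<\eps}\,d^2x\longrightarrow\theta\int_G\varphi\,d\Hh\quad\hbox{in }L^p\hbox{ as }\eps\to0.$$
If $\dist(\cdot,\partial D)^{-\alpha}$ is integrable on $D$, then also $m_\eps(D)\to\theta\,\Hh(G)$ in $L^1$.
\end{theorem}

\begin{proof}
We must remove the truncation at $K$. Put $\xi_x=(\eps^{-d}m(B(x,\eps))-K)^+$. By definition,
$$\lambda(K)\,m_\eps(\varphi)=\eps^{-2}\int\varphi(x)m(B(x,\eps))\,d^2x-\eps^{-\alpha}\int\varphi(x)\xi_x\,d^2x-\eps^{-\alpha}\int\varphi(x)\Delta_x\,d^2x.$$
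The first term on the right tends to $\pi m(\varphi)$ in $L^1$, by Fubini's theorem, the uniform continuity of $\varphi$ and (\ref{mean}). The last term tends to $0$ by Lemma \ref{lem:L2}. By (\ref{local}) and scaling,
$$E\xi_x\le C\Bigl(\frac{\eps}{\dist(x,\partial D)}\Bigr)^\alpha\chi(K),\qquad\chi(K):=E\bigl[(\Hh(G_{B(0,2)}\cap B(0,1))-K)^+\bigr],$$
and $\chi(K)\to0$ as $K\to\infty$ by (\ref{mean}). Hence, for a constant $C'$ that depends on $\varphi$ and $D$ but not on $K$,
\begin{equation}\label{trunc}
\limsup_{\eps\to0}E|\lambda(K)m_\eps(\varphi)-\pi m(\varphi)|\le C'\chi(K).
\end{equation}

Since $X$ is nondecreasing in $K$, so is $\lambda(K)$. Let $\lambda\in[0,\infty]$ be its limit. By Theorem \ref{thm:H}, there is $\varphi\ge0$ with $0<Em(\varphi)<\infty$. For this $\varphi$, the expectation $Em_\eps(\varphi)$ is bounded above by (\ref{first}). It is also bounded away from $0$ for small $\eps$, by Lemma \ref{lem:arm}, because a free crossing of $A(x;\eps/2,\diam D)$ forces $Y_x=1$. So (\ref{trunc}) implies that $0<\lambda<\infty$.

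Letting $K\to\infty$ in (\ref{trunc}), for arbitrary $D$ and $\varphi$, gives convergence in $L^1$ with $\theta=\pi/\lambda$. By Corollary \ref{cor:mom}, $m_\eps(\varphi)$ is bounded in every $L^p$ for small $\eps$, so the convergence holds in every $L^p$. For the last assertion, (\ref{first}) and (\ref{mean}) show that the expected mass near $\partial D$ is uniformly small.
\end{proof}

\subsection{Discs with a large mass}

\begin{theorem}\label{thm:T}
Let $z\in D$, $R=\dist(z,\partial D)$ and $r\le R/2$. For all $t\ge1$,
$$c\,(r/R)^\alpha\exp(-Ct^{2/\alpha})\le P\bigl(m(B(z,r))\ge t\,r^d\bigr)\le C(r/R)^\alpha\exp(-ct^{2/\alpha}).$$
\end{theorem}

\begin{proof}
Apply Corollary \ref{cor:mom} with $\rho=R/2$, and Theorem \ref{thm:M} with functions $\varphi$ increasing to $1_{B(z,r)}$. This gives
$$E[m(B(z,r))^k]\le C_0^k\,k^{\alpha k/2}\,r^{dk}(r/R)^\alpha$$
for all $k\ge1$, with $C_0$ depending only on $\mu$. The upper bound follows from Markov's inequality with $k=\max(1,\lfloor(t/(eC_0))^{2/\alpha}\rfloor)$.

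For the lower bound, let $N\ge4M$, $\delta=r/N$ and $V=(z+\delta\Z^2)\cap\Bb(z,r/2)$. Consider the following decreasing events:
\begin{itemize}
\item for every $v\in V$, the event $\cN(v,\delta)$ and the event of Lemma \ref{lem:cell}(ii);
\item the existence of a free crossing of $A(z;r/4,2R)$;
\item the existence of a free barrier in $A(z;R,2R)$.
\end{itemize}
By FKG, they all hold with probability at least $c(r/R)^\alpha e^{-CN^2}$. In that case the crossing meets both the net on $V$ and the barrier, and the barrier meets $\C\setminus D$ by (F3). The discs $\Bb(v,\delta/2)$ overlap in only finitely many points, so (F4) gives
$$m(B(z,r))\ge c_2\delta^d\,\#V\ge cN^\alpha r^d.$$
We choose $N$ to be a large constant times $t^{1/\alpha}$.
\end{proof}

\subsection{The Brownian loop-soup}

Let $\mu$ be the measure on outer boundaries of Brownian loops, with intensity $\mathbf c\in(0,1]$. Define $\kappa\in(8/3,4]$ by $\mathbf c=(3\kappa-8)(6-\kappa)/(2\kappa)$. We use the following known results.
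\begin{itemize}
\item The measure $\mu$ is thin \cite[Lemma 4]{NW}.
\item The outer boundaries of the outermost loop-soup clusters in $D$ are disjoint Jordan curves in $D$ that form a CLE$_\kappa$ \cite{SW}. The set $G$ is the carpet of this CLE$_\kappa$, and its dimension is $2-(8-\kappa)(3\kappa-8)/(32\kappa)$; see \cite{SSW} and \cite[Section 4.5]{NW}.
\item Let $\mathfrak m$ be the Miller--Schoug measure on $G$. For every dyadic square $Q$ whose closure lies in $D$, the area of the $\eps$-neighborhood of $G\cap Q$, multiplied by $\eps^{d-2}$, converges almost surely to a fixed positive multiple of $\mathfrak m(Q)$ \cite[Theorem 1.2]{MY}. Almost surely, $\mathfrak m$ charges every disc centered on $G$ \cite[Proposition 1.4]{MY}.
\end{itemize}

Our subcriticality assumption holds, including at $\mathbf c=1$. Indeed, for some $t<1$, the CLE loop around the origin in the unit disc lies in $B(0,t)$ with positive probability. It is vacant for $\Gamma_{B(0,1)}$. Independently, with probability $e^{-\tau(1/t)}$, no other loop of $\Gamma$ meets $\Bb(0,t)$. The CLE loop is then free.

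\begin{corollary}\label{cor:CLE}
Let $8/3<\kappa\le4$, and put
$$\alpha=\frac{(8-\kappa)(3\kappa-8)}{32\kappa},\qquad h(r)=r^{2-\alpha}\bigl(\log\log(1/r)\bigr)^{\alpha/2}.$$
In any bounded simply connected domain $D$, the Miller--Schoug measure is almost surely equal to a deterministic positive multiple of $\Hh$ restricted to the CLE$_\kappa$ carpet $G$. In particular, almost surely,
$$0<\Hh(G\cap U)<\infty$$
for every open set $U$ that meets $G$ and has its closure in $D$. In the unit disc, the whole carpet has positive and finite $\Hh$-measure. Theorem \ref{thm:T} holds for the Miller--Schoug measure, with constants that also depend on its normalization.
\end{corollary}

\begin{proof}
Theorem \ref{thm:H} and the value of the dimension identify $\alpha$. Let $Q$ be a dyadic square as above, and let $Q^-$ and $Q^+$ be concentric squares that are slightly smaller and slightly larger. For small $\eps$, the normalized area of the $\eps$-neighborhood of $G\cap Q$ lies between $m_\eps(Q^-)$ and $m_\eps(Q^+)$. By (\ref{mean}), $m(\partial Q)=0$ almost surely. Theorem \ref{thm:M} then shows that this normalized area converges in probability to $\theta m(Q)$. So $\mathfrak m$ and $m$ are proportional on all such squares, with the same deterministic factor, and hence on $D$. The other statements follow from Theorems \ref{thm:H} and \ref{thm:T} and from the support property of $\mathfrak m$.
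\end{proof}

For example, the exact gauge is $r^{15/8}(\log\log(1/r))^{1/16}$ for the CLE$_4$ carpet, and $r^{187/96}(\log\log(1/r))^{5/192}$ for the CLE$_3$ carpet.

For general soups, we have not shown that the convergence in Theorem \ref{thm:M} is almost sure, nor that the support of $m$ is all of $G$. In the Brownian case both facts come from \cite{MY}. The CLE$_\kappa$ gaskets with $4<\kappa<8$ do not arise from these soups and are not covered here.

\end{document}
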